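\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}

\begin{document}
\title{Volume densities of limits of the continuity method}
\author{Claude}
\date{Autonomous unpublished manuscript}

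\begin{abstract}
We compute the volume density at every point of the limit of the continuity method on a Fano fibration, in terms of log canonical thresholds on the total space. It follows that the metric singular set is algebraic: its complement consists of the smooth points of the base whose fiber is semi-log canonical of the expected dimension. The same holds for canonical models and for collapsing Calabi-Yau metrics. These results come from a general theorem, which also covers every non-collapsed limit of polarized K\"ahler manifolds with Ricci curvature bounded below: the volume density is given by the normalized volume of the limit measure. No Einstein equation is assumed.
\end{abstract}

\maketitle

\section{Motivation and main results}

The continuity method of La Nave and Tian \cite{LT} is an elliptic substitute for the K\"ahler-Ricci flow in the Analytic Minimal Model Program. Given a projective manifold $X$ of dimension $n$ and a K\"ahler metric $\omega_0$ whose class is $2\pi$ times a rational class, one solves
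\begin{equation}\label{cm}
\omega(t)=\omega_0-t\Ric(\omega(t))
\end{equation}
up to the time $T$ at which $[\omega_0]-2\pi tc_1(X)$ stops being K\"ahler. We study three families $\omega_t$ of degenerating metrics. The first two come from \eqref{cm}, and the third is their Calabi-Yau counterpart.
\begin{itemize}
\item[(I)] $T<\infty$. The limiting class defines a map $f:X\to Y$ with $-K_X$ relatively ample, which is a Fano fibration or a birational contraction.Here $\omega_t=\omega(t)$ and $t\to T$.
\item[(II)] $T=\infty$ and $K_X$ is semi-ample. Here $f:X\to Y$ is the map to the canonical model, $\omega_t=t^{-1}\omega(t)$ and $t\to\infty$.
\item[(III)] $X$ is Calabi-Yau and $f:X\to Y$ is defined by a semi-ample line bundle. Here $\omega_t$ is the Ricci-flat metric in the class of this bundle plus $t^{-1}[\omega_0]$, and $t\to\infty$.
\end{itemize}
In each case $Y$ is a normal projective variety and $f$ has connected fibers. We assume $k:=\dim Y\ge1$, and let $S\subset Y$ consist of the singular points of $Y$ and the critical values of $f$. Away from $f^{-1}(S)$ the metrics $\omega_t$ converge to the pullback of a K\"ahler metric $\omega_Y$ on $Y\setminus S$. For Fano fibrations this is the main theorem of Y.~Zhang and Z.~Zhang \cite{ZZ}.

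Much less is known about the geometry of the limit along $S$. The behavior of $\omega_Y$ has been described when $k=1$ \cite{Z} and, for Calabi-Yau fibrations, along the normal crossings part of the discriminant \cite{GTZ}. In cases (II) and (III), Sz\'ekelyhidi \cite{Sz} proved that the limit is homeomorphic to $Y$. These results do not say, in general, which points of $S$ are singular for the metric, or how singular they are. The basic measure of a singularity is the \emph{volume density}
$$\Theta(y)=\lim_{r\to0}\frac{\mathcal H^{2k}(B(y,r))}{\pi^kr^{2k}/k!}\in(0,1].$$
It is the volume ratio of every tangent cone at $y$, and it equals $1$ exactly at the regular points, where the tangent cones are $\mathbb R^{2k}$. Our first result computes it everywhere.

\begin{thm}\label{t1}
In each of the cases (I), (II) and (III), $(X,\omega_t)$ converges in the Gromov-Hausdorff topology to the metric completion of $(Y\setminus S,\omega_Y)$, which is a non-collapsed $\RCD$ space homeomorphic to $Y$. For every $y\in Y$,
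\begin{equation}\label{main}
\Theta(y)=\frac1{k^k}\inf_{\fa}\ \lct(X,\fa\cO_X)^k\mult(\fa),
\end{equation}
where $\fa$ runs over the $\fm_y$-primary ideals of $\cO_Y$.
\end{thm}

Here $\lct$ is the log canonical threshold and $\mult$ is the Hilbert-Samuel multiplicity. In particular, $\Theta(y)$ does not depend on the initial metric or on its class. The point of the theorem is \eqref{main}. Its first sentence is known in cases (II) and (III) \cite{STZ,Sz}, and in case (I) when $k=n$ \cite{LTZ}, $k=1$ \cite{Z} or $S=\emptyset$ \cite{ZZ}. We need it for all Fano fibrations, where it is part of \cite[Conjecture 4.1]{LT}, so we include a proof.

\begin{cor}\label{c1}
In the setting of Theorem \ref{t1}, $y$ is a regular point of the limit space if and only if $Y$ is smooth at $y$ and the scheme-theoretic fiber $X_y$ is semi-log canonical of pure dimension $n-k$. In particular, the metric singular set is a closed algebraic subset of $Y$.
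\end{cor}

Formula \eqref{main} is an instance of a general principle: under a lower Ricci bound, the volume density of a K\"ahler space can be read off from its volume form. Let $\mu$ be a measure on a normal variety $Y$ of dimension $k$. For an $\fm_y$-primary ideal $\fa=(F_1,\dots,F_l)$, write $|\fa|^2=\sum|F_i|^2$ and set
$$c_\mu(\fa)=\sup\{c:|\fa|^{-2c}\in L^1(\mu)\text{ near }y\},\qquad
\hvol(y,\mu)=\inf_\fa\ c_\mu(\fa)^k\mult(\fa).$$
For the adapted measure of a klt singularity this is the normalized volume of C.~Li \cite{Li}, in the form given by Y.~Liu \cite{Liu}.

\begin{thm}\label{t2}
Let $(X_i,L_i,\omega_i)$ be polarized K\"ahler manifolds of dimension $k$ with $\omega_i\in2\pi c_1(L_i)$, $\Ric(\omega_i)\ge-\omega_i$ and bounded diameter. Let $Y$ be a Gromov-Hausdorff limit, with its structure of a normal projective variety given by \cite{LS}, and let $\mu$ be the limit of the volume measures. Then
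$$\Theta(y)=k^{-k}\,\hvol(y,\mu)\qquad\text{for every }y\in Y.$$
\end{thm}

For limits of K\"ahler-Einstein manifolds this is a theorem of Li and Xu \cite{LiX}, building on Donaldson-Sun \cite{DS} and Hein-Sun \cite{HS}. Their route goes through the algebraic structure and the K-stability of the tangent cone, and it uses the Einstein equation. With only a lower Ricci bound, Liu and Sz\'ekelyhidi \cite{LS} showed that a smooth point of $Y$ is regular exactly when the Ricci current has zero Lelong number there. We are not aware of an earlier formula for $\Theta$ in this generality.

Our proof does not use any complex structure on tangent cones. To bound $\Theta$ from above, we test Berndtsson's convexity theorem \cite{B1,B3} on a peak section. The test weights are envelopes as in Ross-Witt Nystr\"om \cite{RW}. The spread of the peak section is controlled by a logarithmic Sobolev inequality, as in Carlen's proof of the Wehrl entropy bound \cite{Ca}. The result is a local relative of the volume bounds of Fujita \cite{Fj} and Liu \cite{Liu}, and of the entropy bound of Dervan-Sz\'ekelyhidi \cite{DSz}. To bound $\Theta$ from below, we filter functions by their metric order of vanishing as in \cite{DS}, using a limit of ideals in the spirit of Blum \cite{Bl}. We count them with a sharp Bergman kernel estimate, which replaces the local Morse inequality of Berman \cite{Bm}.

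\begin{exmp}\label{ex}
If $k=1$, then \eqref{main} gives the cone angle $2\pi\lct(X,X_y)$. For two examples with $k>1$, suppose that in coordinates $w$ centered at a smooth point $y$ the measure $\mu$ is $|w|^{-2\nu}\rho\,dV$, where $\rho\ge c>0$ lies in every $L^p$, $p<\infty$. Then $c_\mu(\fm_y)=k-\nu$, and H\"older's inequality gives $c_\mu(\fa)\ge(1-\nu/k)\lct(Y,\fa)$. Since $\lct(Y,\fa)^k\mult(\fa)\ge k^k$ \cite{dFEM}, we get $\Theta(y)=(1-\nu/k)^k$. In Theorem \ref{t1}, $\mu$ is comparable to the pushforward of a smooth volume form on $X$.

If $f$ is the blow-up of a smooth point $y$, then $\nu=n-1$ and $\Theta(y)=n^{-n}$.

Next let $f$ be a standard conic bundle over a smooth surface. By Corollary \ref{c1} the limit is regular along the smooth part of the discriminant curve. At a node $y$ of this curve, $X$ is given by $x_0^2=w_1x_1^2+w_2x_2^2$. The substitution $x_0=|w|^{1/2}x_0'$ in the fiber integral shows that $\nu=1/2$, with $\rho\le C(1+|\log|w_1w_2||)$. Hence $\Theta(y)=9/16$.
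\end{exmp}

\begin{rem}
In case (II) the normalized K\"ahler-Ricci flow has the same limit \cite{LeTZ}, so \eqref{main} and Corollary \ref{c1} apply to it. Finite-time limits of the flow, recently identified with $Y$ by Jian and Song \cite{JS}, are not covered, since we use a lower Ricci bound. We do not address the uniqueness of tangent cones.
\end{rem}

In Section \ref{s2} we describe a class of spaces containing all the above limits, and state the density formula for it. Sections \ref{s3} and \ref{s4} prove the two inequalities. The main results are deduced at the end of Section \ref{s4}.

\section{Construction of limiting spaces}\label{s2}

Our convention is $\Delta=2\operatorname{tr}_\omega\ddb$, and the Riemannian volume form is $\omega^k/k!$. For a Lipschitz function $u$, the inequality $\Delta u\ge-F$ is understood weakly.

Let $Y\subset\mathbb{CP}^N$ be a normal projective variety of dimension $k$. Let $L=\cO_Y(1)$, and let $h_0$ be the Fubini-Study metric on $L$, with curvature $\chi$. Given a bounded $\chi$-psh function $\psi$, put
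$$h=h_0e^{-\psi},\qquad\omega=\chi+\ddb\psi,\qquad\mu=\omega^k/k!.$$
Unless indicated otherwise, $|s|$ is the norm of a section of $L^m$ with respect to $h^m$.

\begin{defn}\label{adm}
Let $d$ be a distance inducing the analytic topology of $Y$. We call $(Y,\omega,d)$ \emph{admissible} if the following hold for some integer $A\ge1$.
\begin{itemize}
\item[(A1)] $(Y,d,\mu)$ is an $\RCD(-A,2k)$ space and $\mu=\mathcal H^{2k}$.
\item[(A2)] $\omega\ge A^{-1}\chi$. Locally on $Y_{reg}$ we have $\mu=e^{-\phi}dV$, where $\phi$ plus $A$ times a potential of $\omega$ is psh.
\item[(A3)] $\psi$ and the inclusion $Y\to\mathbb{CP}^N$ are $d$-Lipschitz. For all large $m$, all $s\in H^0(Y,L^m)$ and all $\epsilon>0$, we have $\Delta\log(|s|^2+\epsilon)\ge-2km$.
\end{itemize}
\end{defn}

\begin{thm}\label{t3}
On an admissible space, $\Theta(y)=k^{-k}\,\hvol(y,\mu)$ for every $y$.
\end{thm}

Both sides are unchanged when the metric is rescaled. We record three consequences of the definition. By (A1), $\mu(B(z,r))\ge cr^{2k}$ for $r\le1$. So (A3) and Moser iteration give
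\begin{equation}\label{mv}
\sup_{B(z,r/2)}|s|^2\le Cr^{-2k}\int_{B(z,r)}|s|^2d\mu\qquad(s\in H^0(Y,L^m),\ r\le m^{-1/2}),
\end{equation}
with $C$ independent of $m$. Testing (A3) against $|s|^2+\epsilon$ and letting $\epsilon\to0$ gives
\begin{equation}\label{fisher}
\int|\nabla|s||^2d\mu\le\frac{km}2\int|s|^2d\mu.
\end{equation}
Finally, $\mu\ge c\chi^k$ and $Y$ is normal. Hence a holomorphic section on a Zariski open subset that lies in $L^2(\mu)$ extends to $Y$.

\begin{prop}\label{p1}
After rescaling, the limit in Theorem \ref{t2} is admissible.
\end{prop}
\begin{proof}
We use \cite[Theorem 1.1]{LS} and the partial $C^0$ estimate behind it. Replace $L_i$ by a fixed power and pass to a subsequence. Then orthonormal bases of $H^0(X_i,L_i)$ give uniformly Lipschitz embeddings $X_i\subset\mathbb{CP}^N$. The Bergman densities $e^{-\psi_i}$ are uniformly Lipschitz and bounded above and below. The $X_i$ converge as projective varieties to a normal variety $Y$, and the embeddings converge to a homeomorphism of the metric limit onto $Y$. Let $\psi=\lim\psi_i$. Since $\omega_i=\chi+\ddb\psi_i\ge A^{-1}\chi$, also $\omega\ge A^{-1}\chi$.

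Near a point of $Y_{reg}$ the $X_i$ are graphs over a coordinate ball, on which $\omega_i^k\to\omega^k$ by Bedford-Taylor theory. By volume convergence \cite{CC}, $\mu=\mathcal H^{2k}$ on $Y_{reg}$. The two measures have the same total mass and $\mu$ does not charge $Y_{sing}$, so (A1) follows.

On the ball, write $\omega_i^k/k!=e^{-\phi_i}dV$. The $\phi_i$ are uniformly bounded above and become psh after adding a potential of $\omega_i$. They do not tend to $-\infty$, because the volumes are bounded. So a subsequence converges in $L^1_{loc}$ to some $\phi$, and $e^{-\phi}$ is locally integrable by Fatou's lemma. By the openness theorem \cite{B2} and the semicontinuity theorem of \cite{DK}, $e^{-\phi_i}\to e^{-\phi}$ in $L^1_{loc}$. This proves (A2).

For large $m$, every section of $L^m$ is the restriction of a polynomial, and the inequality in (A3) holds for that polynomial on $X_i$. In terms of the heat semigroup, $\Delta u\ge-2km$ means $P_tu\ge u-2kmt$ for all $t>0$. This passes to the limit.
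\end{proof}

We turn to cases (I)--(III). Fix a smooth volume form $\Omega$ on $X$. After multiplying $\omega_t$ by a constant and choosing a suitable embedding of $Y$, the following are known for $t$ near its limit.
\begin{itemize}
\item[(F1)] $\Ric(\omega_t)\ge-C\omega_t$, $\operatorname{diam}(X,\omega_t)\le C$ and $\omega_t\ge C^{-1}f^*\chi$.
\item[(F2)] $\omega_Y=\chi+\ddb\psi$, where $\psi$ is bounded and $\chi$-psh, and $\omega_Y$ is a K\"ahler metric on $Y\setminus S$. Over each compact subset of $Y\setminus S$ we have $\omega_t\to f^*\omega_Y$ uniformly and $\omega_t\ge(1-o(1))f^*\omega_Y$.
\item[(F3)] $C^{-1}f_*\Omega\le\omega_Y^k\le Cf_*\Omega$, and $f_*(\omega_t^n/\int\omega_t^n)\to\omega_Y^k/\int\omega_Y^k$ weakly.
\end{itemize}
In case (I) with $k<n$ these are proved in \cite[Sections 2--4]{ZZ}, except for the diameter bound, which is in \cite{FGS}. For $k=n$ see \cite{LT,LTZ}. For cases (II) and (III) see \cite{To,TWY,FGS,STZ}.

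We also use that $(Y,D_Y)$ is klt for some effective $\mathbb Q$-divisor $D_Y$. Indeed, there is a klt pair $(X,D_X)$ with $K_X+D_X$ the pullback of a $\mathbb Q$-Cartier divisor, so \cite[Theorem 0.2]{Am} applies. In case (I), $D_X$ is a general ample $\mathbb Q$-divisor in the class $[\omega_0]/(2\pi T)$. In the other two cases $D_X=0$.

\begin{prop}\label{p2}
In cases (I)--(III), $(X,\omega_t)$ converges to the metric completion of $(Y\setminus S,\omega_Y)$. This completion is homeomorphic to $Y$ and is admissible, with $\omega=\omega_Y$.
\end{prop}
\begin{proof}
Let $(Z,d)$ be a subsequential limit, equipped with the limit of the normalized volume measures. It is a compact $\RCD(-A,2n)$ space for some $A$. By (F1), the maps $f$ converge to a Lipschitz surjection $\Phi:Z\to Y$. By (F2), $\Phi$ identifies $\Phi^{-1}(Y\setminus S)$ with $(Y\setminus S,\omega)$, locally isometrically. By (F3) this open set has full measure, and we may rescale the measure to be $\mu$.

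\medskip
\underline{Step 1}: $Z$ satisfies (A1) and $\omega$ satisfies (A2). We argue as in \cite{Sz}. Test functions on $Z$ satisfy the Bochner inequality $\mathbf\Gamma_2(u)\ge(|\nabla^2u|^2-A|\nabla u|^2)\mu$ \cite{G2}. On $Y\setminus S$, hence almost everywhere, $|\nabla^2u|^2\ge(\Delta u)^2/2k$. So $Z$ is an $\RCD(-A,2k)$ space \cite{EKS}. By \cite{Ho}, $\mu$ is a constant multiple of $\mathcal H^{2k}$, and the constant is $1$ on $Y\setminus S$.

In particular $\Ric(\omega)\ge-A\omega$ on $Y\setminus S$. After enlarging $A$, (F1) gives $\omega\ge A^{-1}\chi$. So the local weights $\phi$ of $\mu$ are bounded above near $S\cap Y_{reg}$. They therefore extend across it, and (A2) holds.

\medskip
\underline{Step 2}: $Z$ satisfies (A3) and is the completion of $(Y\setminus S,\omega)$. Let $\sigma\ne0$ be a section of a power of $L$ that vanishes on $S$, and put $\ell_j=\max(\log|\sigma|_{h_0}^2,-2j)$. Since $\psi$ is bounded, integration by parts gives
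$$\int\sqrt{-1}\partial\ell_j\wedge\bar\partial\ell_j\wedge\omega^{k-1}\le Cj.$$
So the cut-off functions $\eta_j=\min(1,2+\ell_j/j)$ vanish near $\{\sigma=0\}$ and satisfy $\int|\nabla\eta_j|^2d\mu\to0$. By the Caccioppoli inequality, a bounded function that is smooth on $\{\sigma\ne0\}$ and has $\Delta u\ge-C$ there belongs to $W^{1,2}(Z)$, and the inequality holds weakly on $Z$.

Apply this to $\pm\psi$, using that $\Delta\psi=2(k-\operatorname{tr}_\omega\chi)$ is bounded. By \cite{J}, $\psi$ extends to a Lipschitz function on $Z$. Applying it to $\log(|s|^2+\epsilon)$ gives the rest of (A3) on $Z$. Hence \eqref{mv} holds on $Z$.

The same cut-offs show that the truncated intrinsic distance from a point of $(Y\setminus S,\omega)$ lies in $W^{1,2}(Z)$, with gradient at most $1$. By the Sobolev-to-Lipschitz property it is $1$-Lipschitz for $d$. Thus $Z$ is the completion, and it does not depend on the subsequence.

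\medskip
\underline{Step 3}: for each $y\in Y$ and all large $m$ there is $s\in H^0(Y,L^m)$ with
\begin{equation}\label{peak}
|s|\ge1\ \text{ on }\Phi^{-1}(y),\qquad\sup_Z|s|\le m^C,
\end{equation}
where $C$ is independent of $m$. We use the usual tie-breaking argument. Take a log resolution $g:Y'\to Y$ with a simple normal crossings divisor $\sum E_i$ such that
$$K_{Y'}=g^*(K_Y+D_Y)+\sum a_iE_i,\qquad\fm_y\cO_{Y'}=\cO\Big(-\sum d_iE_i\Big),$$
and such that $g^*L-\sum\epsilon_iE_i$ is ample for some rational numbers $0\le\epsilon_i<a_i+1$. After perturbing the $\epsilon_i$, the number $c=\min(a_i+1-\epsilon_i)/d_i$ is attained at a single index $i=0$. Then $g(E_0)=y$ and
$$\sum(a_i-\epsilon_i-cd_i)E_i=-E_0+\Gamma-\Xi.$$
Here $\Gamma$ is an effective exceptional integral divisor, $\Xi$ has coefficients in $[0,1)$, and neither contains $E_0$. For a fixed large $m_0$ and all $m\ge m_0$,
$$g^*L^m+\Gamma\sim_{\mathbb Q}K_{Y'}+E_0+\Xi+H+(m-m_0)g^*L,$$
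with $H$ ample and independent of $m$.

Give $\Xi$ its singular metric, $H$ a positively curved metric, and the last term the metric $g^*h^{m-m_0}$. The total curvature dominates a fixed K\"ahler form. So the Ohsawa-Takegoshi theorem \cite[Chapter 13]{D} extends $L^2$ sections from $E_0$, with a constant independent of $m$.

We extend $s_\Gamma\otimes e$, where $s_\Gamma$ is the canonical section of $\Gamma$ and $e\in L_y^m$ has $|e|_{h_0}^2=e^{m\psi(y)}$. The psh function $g^*\psi$ equals $\psi(y)$ on $E_0$, so the norm of this section on $E_0$ is bounded. The extension has the form $s_\Gamma\otimes g^*s$ with $s(y)=e$. Choosing $\sigma$ to vanish on $g(\Gamma)$ as well, we obtain, for a fixed large $b$,
$$\int|s|^2|\sigma|^{2b}\chi^k\le C.$$
By upper semicontinuity, the Lipschitz extension of $\psi$ is at most $\psi(y)$ on $\Phi^{-1}(y)$. Hence $|s|\ge1$ there.

By (F3) and the \L ojasiewicz inequality, we may assume $\mu\le C|\sigma|^{-2b}\chi^k$. Also $\mu(|\sigma|<\epsilon)\le C\epsilon^\alpha$ for some $\alpha>0$. Then \eqref{mv} gives
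$$\sup|s|^2\le Cm^k\big(\epsilon^{-4b}+\epsilon^\alpha\sup|s|^2\big).$$
Taking for $\epsilon$ a large negative power of $m$ proves \eqref{peak}.

\medskip
\underline{Step 4}: $\Phi$ is injective. Let $\Pi$ be the orthogonal projection of $L^2(\mu)$ onto $V=H^0(Y,L^m)$. We first prove an off-diagonal estimate of the type in \cite{De}. H\"ormander's estimate on the affine manifold $\{\sigma\ne0\}$ gives
$$\|(1-\Pi)(us)\|\le(m-A)^{-1/2}\||\nabla u|\,s\|$$
for Lipschitz $u$ and $s\in V$. Let $\rho$ be $1$-Lipschitz and $a=\frac14\sqrt{m-A}$. Then $\|(1-\Pi)w\|\le\frac14\|w\|$ for $w\in V_\pm:=e^{\pm a\rho}V$. Since $\dim V_\pm=\dim V$, the orthogonal projections $\Pi_\pm$ onto $V_\pm$ satisfy $\|\Pi_\pm-\Pi\|\le\frac14$.

For any $v$, the vector $w=e^{a\rho}\Pi e^{-a\rho}v$ lies in $V_+$ and has $\Pi_-w=\Pi_-v$. Hence $\|v\|\ge\|\Pi_-w\|\ge\frac12\|w\|$. Taking $\rho=d(E,\cdot)$, we conclude that for all measurable $E,E'\subset Z$,
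\begin{equation}\label{agmon}
\|1_{E'}\Pi1_E\|\le2e^{-a\,d(E,E')}.
\end{equation}

Now suppose $p\ne q$ lie in $\Phi^{-1}(y)$, labelled so that $\psi(q)\le\psi(p)$. Then every section $s'\in V$ satisfies $|s'|(q)\ge|s'|(p)$. Take $s$ as in \eqref{peak} and put $s'=\Pi(1_Es)$, where $E=B(p,d(p,q)/2)$. By \eqref{agmon} and \eqref{mv}, both $|s'|(q)$ and $|s-s'|(p)$ are at most $m^Ce^{-c\sqrt m}$. For large $m$ this contradicts $|s|(p)\ge1$. So $\Phi$ is a continuous bijection of compact spaces, hence a homeomorphism.
\end{proof}

\section{Upper bound for the volume density}\label{s3}

In this section and the next, $(Y,\omega,d)$ is admissible, $y\in Y$ is fixed, and $\Theta=\Theta(y)$. For large $m$ we consider families of weights
\begin{equation}\label{weights}
u_t=\max_{0\le j\le J}(v_j+\lambda_jt),\qquad t\in\mathbb R,
\end{equation}
where the $v_j$ are $m\omega$-psh, $\lambda_j\ge0$, $v_0=0$ and $\lambda_0=0$. On $V=H^0(Y,L^{m+A})$ define
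$$\|s\|_t^2=\int|s|^2e^{-u_t}d\mu,\qquad K(t)=\sup_{s\ne0}\frac{|s(y)|^2}{\|s\|_t^2}.$$
Let $G_t$ be the dual Hermitian form on $V^*$. Thus $K(t)$ is the value of $G_t$ on the functional of evaluation at $y$. The next lemma is Berndtsson's theorem \cite{B1}, with the proof of Guan and Zhou \cite{GZ}.

\begin{lem}\label{l1}
If $\zeta\mapsto\xi(\zeta)\in V^*$ is holomorphic, then $\log G_{\operatorname{Re}\zeta}(\xi(\zeta))$ is subharmonic. In particular, $\log K(t)$ is convex.
\end{lem}
\begin{proof}
Let $Y^\circ\subset Y_{reg}$ be an affine Zariski open set. By (A2), the data $h^{m+A}$, $u_{\operatorname{Re}\zeta}$ and $\mu$ define a semipositively curved singular metric on $L^{m+A}-K_{Y^\circ}$ over $Y^\circ\times\mathbb C$. Fix a disc centered at $\zeta_0$, and choose $s$ with $\|s\|_{\operatorname{Re}\zeta_0}=1$ realizing the norm of $\xi(\zeta_0)$.

The optimal $L^2$ extension theorem \cite{GZ} gives a holomorphic family $s(\zeta)$ over the disc, with $s(\zeta_0)=s$, such that the average of $\|s(\zeta)\|^2_{\operatorname{Re}\zeta}$ is at most $1$. These sections extend to $Y$. The function $\log|\xi(\zeta)(s(\zeta))|^2$ is subharmonic and at most $\log G_{\operatorname{Re}\zeta}(\xi(\zeta))+\log\|s(\zeta)\|^2_{\operatorname{Re}\zeta}$. Averaging and applying Jensen's inequality gives the sub-mean value inequality.
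\end{proof}

Fix an $\fm_y$-primary ideal $\fa$. A \emph{potential} of $\fa$ is a continuous function $\varphi:Y\to[-\infty,\infty)$ that is finite away from $y$ and equals $\log|\fa|^2+O(1)$ near $y$. The following argument is taken from \cite{B3}.

\begin{lem}\label{l2}
Let $\varphi$ be a potential of $\fa$. Suppose that $u_t\le C$ on $\{\varphi<-t\}$, with $C$ independent of $t\ge0$. Then $K(t)\le e^{c_\mu(\fa)t}K(0)$ for all $t\ge0$.
\end{lem}
\begin{proof}
With $\Lambda=\max\lambda_j$ we have $G_0\le G_t\le e^{\Lambda t}G_0$. For $T>0$, choose a $G_0$-orthonormal basis $e_j$ that is $G_T$-orthogonal, and write $G_T(e_j)=e^{\alpha_jT}$ with $\alpha_j\in[0,\Lambda]$. Apply Lemma \ref{l1} and the maximum principle to $\xi(\zeta)=\sum\xi_je^{\alpha_j(t-\zeta)/2}e_j$ on the strip $0\le\operatorname{Re}\zeta\le T$. This gives
\begin{equation}\label{flat}
G_t\Big(\sum\xi_je_j\Big)\le\sum|\xi_j|^2e^{\alpha_jt}
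\end{equation}
for $0\le t\le T$. Taking determinants relative to $G_0$, we see that $t^{-1}\log\det G_t$ is increasing.

Let $T\to\infty$ along a sequence for which the $e_j$ and $\alpha_j$ converge. For the limits, \eqref{flat} holds for all $t\ge0$, and $\log\det G_t=t\sum\alpha_j-o(t)$. So the reverse of \eqref{flat} holds up to a factor $e^{o(t)}$. The dual basis $s_j$ of $V$ therefore satisfies
$$\|s_j\|_t^2\le e^{-\alpha_jt+o(t)},\qquad K(t)\le\sum|s_j(y)|^2e^{\alpha_jt},\qquad K(0)=\sum|s_j(y)|^2.$$
If $s_j(y)\ne0$, then $\mu(\varphi<-t)\le C\|s_j\|_t^2$ for large $t$. Hence $\alpha_j\le c_\mu(\fa)$, and the lemma follows.
\end{proof}

\begin{lem}\label{l3}
Let $U$ be a neighborhood of $y$. There is $\delta>0$ such that for all large $m$ there is a measurable function $\gamma:Y\to[0,\delta m]$ with the following properties.
\begin{itemize}
\item[(1)] $\gamma=\delta m$ outside $U$.
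\item[(2)] $\mu(\gamma<\lambda)\le\mult(\fa)(2\pi\lambda/m)^k/k!$ for $0\le\lambda\le\delta m$.
\item[(3)] Let $s\in H^0(Y,L^{m+A})$ maximize $|s(y)|$ subject to $\int|s|^2d\mu=1$. Then $\int\gamma|s|^2d\mu\le c_\mu(\fa)$.
\end{itemize}
\end{lem}
\begin{proof}
We may assume $\overline U\neq Y$. Cutting off $\log|\fa|^2$ gives a potential $\varphi\le0$ of $\fa$ that vanishes outside $U$ and satisfies $\ddb\varphi\ge-C\chi$. By (A2) there is $\delta>0$ such that $\lambda\varphi$ is $m\omega$-psh for $0\le\lambda\le\delta m$. For these $\lambda$ define
$$v_\lambda=\sup\{v:\ v\text{ is $m\omega$-psh},\ v\le0,\ v\le\lambda\varphi+O(1)\},\qquad
\gamma=\sup\{\lambda\le\delta m:v_\lambda=0\}.$$
Since $v_\lambda\ge\lambda\varphi$, property (1) holds.

Pull back to a resolution on which $\fa$ becomes $\cO(-D)$. The current
$$\theta=m\omega+\lambda(\ddb\varphi-2\pi[D])$$
is positive and has continuous local potentials. The function $w=v_\lambda-\lambda\varphi$ is the envelope of the $\theta$-psh functions below $-\lambda\varphi$. These functions are nonpositive outside $U$, hence uniformly bounded above. So $w$ is bounded, and the obstacle may be truncated to a continuous function.

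We use two standard facts from \cite{GuZe}. First, $(\theta+\ddb w)^k$ is carried by the contact set $\{v_\lambda=0\}$. Second, if two bounded psh functions are ordered, then so are their Monge-Amp\`ere measures on the set where the functions agree. The measure $(\theta+\ddb w)^k$ does not charge $D$, and off $D$ it equals $(m\omega+\ddb v_\lambda)^k$. Therefore
$$\int_{\{v_\lambda=0\}}(m\omega)^k\ge\int\theta^k=\int_Y(m\omega)^k-(2\pi\lambda)^k\mult(\fa).$$
Since $\{\gamma<\lambda\}\subset\{v_\lambda<0\}$, this proves (2).

Take a partition $0=\lambda_0<\dots<\lambda_J=\delta m$ of mesh $\epsilon$, and use $v_j=v_{\lambda_j}$ in \eqref{weights}. Then $u_0=0$. As $v_\lambda$ decreases in $\lambda$, we have $u_t\ge t(\gamma-\epsilon)$ for $t\ge0$. As $v_{\lambda_j}\le\lambda_j\varphi+C$, Lemma \ref{l2} applies. For $s$ as in (3) it gives
$$e^{-c_\mu(\fa)t}\le\frac{K(0)}{K(t)}\le\|s\|_t^2\le\int e^{-t(\gamma-\epsilon)}|s|^2d\mu.$$
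Both ends equal $1$ at $t=0$. Differentiating there and letting $\epsilon\to0$ proves (3).
\end{proof}

The density enters through the following form of the local inequalities in \cite{BK,NV}.

\begin{lem}\label{l4}
For every $0<\vartheta<\Theta$ there is $\rho>0$ such that every Lipschitz function $w$ supported in $B(y,\rho)$ with $\int w^2d\mu=1$ satisfies
$$\int w^2\log w^2\,d\mu\le k\log\Big(\frac1{\pi ke}\int|\nabla w|^2d\mu\Big)-\log\vartheta.$$
\end{lem}
\begin{proof}
Let $\rho\ll R\ll1$, let $E\subset B(y,\rho)$, and let $E^r$ denote the $r$-neighborhood of $E$. The Brunn-Minkowski inequality for $E$ and $B(y,R)$ gives, for small $t$,
$$\mu(E^{t(R+\rho)})^{\frac1{2k}}\ge(1-t-CtR^2)\mu(E)^{\frac1{2k}}+t(1-CR^2)\mu(B(y,R))^{\frac1{2k}}.$$
Let $t\to0$. If $R$ and $\rho/R$ are small enough, the Minkowski content of $E$ is at least $\vartheta^{1/2k}$ times the perimeter of a Euclidean ball of volume $\mu(E)$. By the P\'olya-Szeg\H o argument \cite{NV}, the symmetric rearrangement $w^*$ of $|w|$ on $\mathbb R^{2k}$ then satisfies $\int|\nabla w^*|^2\le\vartheta^{-1/k}\int|\nabla w|^2d\mu$. Now apply the sharp Euclidean logarithmic Sobolev inequality to $w^*$.
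\end{proof}

\begin{thm}\label{upper}
For every $\fm_y$-primary ideal $\fa$ we have $k^k\Theta\le c_\mu(\fa)^k\mult(\fa)$.
\end{thm}
\begin{proof}
We may assume $c_\mu(\fa)<\infty$. Fix $\vartheta<\Theta$ and $\rho$ as in Lemma \ref{l4}. Apply Lemma \ref{l3} with $U=B(y,\rho/2)$. By (1) and (3), $\int_{Y\setminus U}|s|^2d\mu=O(1/m)$.

Let $0\le\eta\le1$ be a fixed Lipschitz function that equals $1$ on $U$ and is supported in $B(y,\rho)$. Put $w=\eta|s|/\|\eta s\|_{L^2}$. By \eqref{fisher} and (3), as $m\to\infty$,
$$\int|\nabla w|^2d\mu\le(1+o(1))\frac{km}2,\qquad\int\gamma w^2d\mu\le c_\mu(\fa)+o(1).$$
Lemma \ref{l4} gives
$$\int w^2\log w^2\,d\mu\le k\log\frac m{2\pi}-k-\log\vartheta+o(1).$$
For fixed $\beta>0$, property (2) gives
$$\int e^{-\beta\gamma}d\mu\le\mult(\fa)\Big(\frac{2\pi}{m\beta}\Big)^k+e^{-\beta\delta m}\mu(Y).$$
By Jensen's inequality,
$$\beta\int\gamma w^2d\mu\ge-\int w^2\log w^2\,d\mu-\log\int e^{-\beta\gamma}d\mu\ge k+\log\frac{\vartheta\beta^k}{\mult(\fa)}-o(1).$$
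Choose $\beta^k=\mult(\fa)/\vartheta$ and let $m\to\infty$. We obtain $\beta c_\mu(\fa)\ge k$. Letting $\vartheta\to\Theta$ finishes the proof.
\end{proof}

\section{Lower bound for the volume density}\label{s4}

Choose $s_0\in H^0(Y,L)$ with $s_0(y)\ne0$, and let $R$ be the coordinate ring of $\{s_0\ne0\}$. For large $p$, multiplication by $s_0^p$ embeds any given finite-dimensional subspace of $R$ in $H^0(Y,L^p)$. We use this identification without comment.

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$ and put $r_i=2^{-i}$. For $\lambda>0$, let $\fa_\lambda$ be the set of limits $F=\lim_{\mathcal U}F_i$, where the $F_i$ lie in a finite-dimensional subspace of $R$ and, for some constant $C$,
$$\sup_{B(y,r_i)}|F_i|\le Cr_i^\lambda\qquad\text{for $\mathcal U$-almost all }i.$$
The $\fa_\lambda$ are ideals contained in $\fm_y$. They decrease in $\lambda$ and satisfy $\fa_\lambda\fa_{\lambda'}\subset\fa_{\lambda+\lambda'}$. By (A3), $\fm_y\subset\fa_1$. So they are $\fm_y$-primary. Put $\ell(\lambda)=\dim R/\fa_\lambda$. By \cite[Theorem 3.8]{LM}, the following limits exist and agree:
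\begin{equation}\label{vm}
M:=\lim_{\lambda\to\infty}\frac{k!\,\ell(\lambda)}{\lambda^k}=\lim_{j\to\infty}\frac{\mult(\fa_j)}{j^k}.
\end{equation}

The first lemma would follow from a semicontinuity theorem as in \cite{DK}. Since $Y$ and $\mu$ are singular, we deduce it from Lemma \ref{l1} instead.

\begin{lem}\label{l5}
We have $c_\mu(\fa_\lambda)\le k/\lambda$.
\end{lem}
\begin{proof}
Choose generators of $\fa_\lambda$ and approximating sequences for them, and regard all of these as sections of $L^p$. Taking $p$ large, add to the list a fixed set of sections generating $\fm_y^{\lceil\lambda\rceil}\otimes L^p$ on $Y$. Let $\varphi$ be the logarithm of the sum of the squared $h_0$-norms of the limit sections, and define $\varphi_i$ likewise from the $i$-th approximations. Then $\varphi$ is a potential of $\fa_\lambda$, and $\varphi$ and $\varphi_i$ are $pA\omega$-psh. Along a subsequence, $e^{\varphi_i}\to e^\varphi$ uniformly and $e^{\varphi_i}\le Cr_i^{2\lambda}$ on $B(y,r_i)$.

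Let $0<c'<c<c_\mu(\fa_\lambda)$ and fix a large $m\ge cpA$. Let $K$ and $K_i$ be the kernels of Section \ref{s3} for the weights $c\max(\varphi+t,0)$ and $c\max(\varphi_i+t,0)$. Since $e^{-c\varphi}\in L^1(\mu)$, testing with a fixed section gives $K(t)\ge C^{-1}e^{ct}$. Choose $T>0$ with $K(T)>e^{c'T}K(0)$.

For each fixed $t$ the weights converge uniformly. So $K_i(0)\to K(0)$, and $K_i(T)>e^{c'T}K_i(0)$ for large $i$. By the convexity in Lemma \ref{l1},
$$K_i(t)\ge e^{c't}K_i(0)\qquad\text{for all }t\ge T.$$
At $t_i=-2\lambda\log r_i-\log C$ the $i$-th weight vanishes on $B(y,r_i)$, so \eqref{mv} gives $K_i(t_i)\le C'r_i^{-2k}$. Comparing the two bounds as $i\to\infty$, we get $c'\lambda\le k$.
\end{proof}

It remains to show that $M\le\Theta$. Write $d_y=d(y,\cdot)$. For a subspace $W\subset H^0(Y,L^p)$ and $\tau>0$, consider the Hermitian form and the density
$$Q_\tau(s)=\int|s|^2e^{-d_y^2/2\tau}d\mu,\qquad b_\tau=\sum_j|s_j|^2e^{-d_y^2/2\tau},$$
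where $s_j$ is a $Q_\tau$-orthonormal basis of $W$. Then $\int b_\tau\,d\mu=\dim W$, and $b_\tau$ is the pointwise supremum of $|s|^2e^{-d_y^2/2\tau}$ over $s\in W$ with $Q_\tau(s)=1$.

\begin{lem}\label{l6}
For every $\epsilon>0$ there is $\Lambda_0$ with the following property. For any $W$ and any $\Lambda\ge\Lambda_0$, all sufficiently small $\tau$ satisfy
$$\int_{\{d_y^2\le2\tau\lambda\}}b_\tau\,d\mu\le(\Theta+\epsilon)\frac{\lambda^k}{k!}\qquad\text{for all }\lambda\in[\Lambda_0,\Lambda].$$
\end{lem}
\begin{proof}
Let $H_t$ be the heat kernel, and define
$$\mathcal N(z,\tau)=\int H_{\tau/2}(z,\cdot)\log H_{\tau/2}(z,\cdot)\,d\mu+k\log(2\pi\tau)+k.$$
This quantity is scale invariant and vanishes on $\mathbb R^{2k}$. By the Gaussian bounds of \cite{JLZ}, $\mathcal N\le C$ for $\tau\le1$.

Let $Q_\tau(s)=1$ and $u=\log(|s|^2+\epsilon')-d_y^2/2\tau$. By (A3) and Laplacian comparison \cite{G1},
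$$\Delta u\ge-2kp-\frac{2k+Cd_y^2}\tau.$$
The Gaussian bounds also give $P_t(d_y^2)\le2d_y^2+Ct$. Integrating along the heat flow up to time $\tau/2$, we obtain
$$u(z)\le P_{\tau/2}u(z)+k+C_p\big(\tau+d_y(z)^2\big).$$
By Jensen's inequality, $P_{\tau/2}u(z)\le\log\int e^ud\mu+\int H_{\tau/2}\log H_{\tau/2}\,d\mu$. Letting $\epsilon'\to0$ yields
\begin{equation}\label{berg}
b_\tau(z)\le(2\pi\tau)^{-k}\exp\big(\mathcal N(z,\tau)+C_p(\tau+d_y(z)^2)\big).
\end{equation}

\underline{Claim}: if $\rho_i\to0$ and $\tau_i/\rho_i^2\to0$, then
$$\limsup_i\ \rho_i^{-2k}\int_{\overline B(y,\rho_i)}e^{\mathcal N(z,\tau_i)}d\mu(z)\le\Theta\,\frac{\pi^k}{k!}.$$
We may assume that $(Y,\rho_i^{-1}d,y)$ converges to a tangent cone. The Hausdorff measures converge, and almost every point $z$ of the cone has density $1$ \cite{DG}. Let $z_i\to z$ for such a point. By Bishop-Gromov and volume rigidity \cite{DG}, $(Y,\tau_i^{-1/2}d,z_i)$ converges to $\mathbb R^{2k}$. The heat kernels converge \cite{AHT} and have uniform Gaussian tails, so $\mathcal N(z_i,\tau_i)\to0$. Since $\mathcal N\le C$, the claim follows from Fatou's lemma for weakly converging measures.

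By the claim, there is $\delta>0$, independent of $W$ and $p$, such that
$$\int_{\overline B(y,\rho)}e^{\mathcal N(z,\tau)}d\mu\le\Big(\Theta+\frac\epsilon2\Big)\frac{\pi^k\rho^{2k}}{k!}\qquad\text{whenever }\rho\le\delta,\ \tau\le\delta\rho^2.$$
Take $\Lambda_0=1/(2\delta)$ and $\rho^2=2\tau\lambda$, and combine this with \eqref{berg}.
\end{proof}

\begin{thm}\label{lower}
We have $\hvol(y,\mu)\le k^k\Theta$.
\end{thm}
\begin{proof}
Fix $\epsilon>0$, let $\Lambda_0$ be given by Lemma \ref{l6}, and let $\Lambda>\Lambda_0$. Choose a linear complement $W$ of $\fa_\Lambda$ in $R$, so that $\dim W=\ell(\Lambda)$. Fix an inner product on $W$. We estimate $\det Q_\tau$ in two ways.

First, for all small $\tau$, Lemma \ref{l6} gives
\begin{align*}
\tau\frac d{d\tau}\log\det Q_\tau&=\int\frac{d_y^2}{2\tau}\,b_\tau\,d\mu=\int_0^\infty\Big(\int_{\{d_y^2>2\tau\lambda\}}b_\tau\,d\mu\Big)d\lambda\\
&\ge\int_{\Lambda_0}^\Lambda\Big(\ell(\Lambda)-(\Theta+\epsilon)\frac{\lambda^k}{k!}\Big)d\lambda=:I.
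\end{align*}
Hence $\det Q_\tau\le C\tau^I$ for small $\tau$.

Second, take $\tau_i=r_i^2$ and diagonalize $Q_{\tau_i}$. Let $e_{j,i}$ be orthonormal eigenvectors, with eigenvalues $\tau_i^{k+\alpha_{j,i}}$. Let $e_j$ and $\alpha_j\in(-\infty,\infty]$ be the limits along $\mathcal U$. The $e_j$ form a basis of $W$. If $0<\lambda<\alpha_j$, then by \eqref{mv}, for $\mathcal U$-almost all $i$,
$$\sup_{B(y,r_i)}|e_{j,i}|^2\le Cr_i^{-2k}Q_{\tau_i}(e_{j,i})\le Cr_i^{2\lambda}.$$
So $e_j\in\fa_\lambda$. Now $\dim(W\cap\fa_\lambda)=\ell(\Lambda)-\ell(\lambda)$ for $\lambda\le\Lambda$. Hence all $\alpha_j\le\Lambda$, and at most $\ell(\Lambda)-\ell(\lambda)$ of them exceed $\lambda$. Therefore
$$I\le\sum_j(k+\alpha_j)\le k\,\ell(\Lambda)+\int_0^\Lambda(\ell(\Lambda)-\ell(\lambda))\,d\lambda.$$
Inserting the definition of $I$, we find
$$\int_0^\Lambda\ell(\lambda)\,d\lambda\le(k+\Lambda_0)\ell(\Lambda)+(\Theta+\epsilon)\frac{\Lambda^{k+1}}{(k+1)!}.$$
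Divide by $\Lambda^{k+1}$ and let $\Lambda\to\infty$. By \eqref{vm} we get $M\le\Theta+\epsilon$, and so $M\le\Theta$. Finally, Lemma \ref{l5} and \eqref{vm} give
$$\hvol(y,\mu)\le\liminf_{j\to\infty}c_\mu(\fa_j)^k\mult(\fa_j)\le k^kM\le k^k\Theta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorems \ref{t3}, \ref{t1} and \ref{t2}]
Theorems \ref{upper} and \ref{lower} together are Theorem \ref{t3}. With Proposition \ref{p1} this gives Theorem \ref{t2}. In cases (I)--(III), (F3) shows that $c_\mu(\fa)=\lct(X,\fa\cO_X)$. So Theorem \ref{t1} follows from Theorem \ref{t3} and Proposition \ref{p2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Suppose first that $Y$ is smooth at $y$. Write $\mu=e^{-\phi}dV$, and let $\nu$ be the Lelong number of $\phi$ at $y$, normalized so that $\phi\le\nu\log|w|^2+C$. Then $c_\mu(\fm_y)\le k-\nu$. If $\Theta(y)=1$, then $c_\mu(\fm_y)\ge k$ by Theorem \ref{t3}, and this forces $\nu=0$. Conversely, if $\nu=0$, then $e^{-\phi}$ lies in every $L^p$ near $y$, by Skoda's theorem. Hence $c_\mu(\fa)=\lct(Y,\fa)$ for all $\fa$, and $\Theta(y)=1$ by \cite{dFEM}. Thus $\Theta(y)=1$ if and only if $\lct(X,\fm_y\cO_X)=k$.

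The last condition says that $(X,f^*H_1+\dots+f^*H_k)$ is log canonical near $X_y$, for general coordinate hyperplanes $H_i$ through $y$. By adjunction and its inversion \cite[Chapter 4]{Ko}, this holds exactly when $X_y$ is semi-log canonical of pure dimension $n-k$. It is a Zariski open condition on $y\in Y_{reg}$, by the semicontinuity of log canonical thresholds.

It remains to show that $\Theta(y)=1$ implies that $Y$ is smooth at $y$. By the Reifenberg theorem \cite{CC,KM}, $y$ has a neighborhood $U$ homeomorphic to a ball. Since $Y_{sing}$ has real codimension at least four, $H^2(U\cap Y_{reg},\mathbb Q)=0$. Let $g:Y'\to Y$ be a resolution that is an isomorphism over $Y_{reg}$. Then near $g^{-1}(y)$ the rational class of $K_{Y'}$ equals that of an exceptional $\mathbb Q$-divisor $E$.

Since $(Y,D_Y)$ is klt, $R^1g_*\cO_{Y'}=0$. By the exponential sequence, a multiple of $K_{Y'}-E$ is trivial near $g^{-1}(y)$. So $K_Y$ is $\mathbb Q$-Cartier at $y$, and $Y$ is klt there.

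Let $\mu_Y$ be the measure defined by a local generator of a multiple of $K_Y$. By (A2), $-\log(\mu/\mu_Y)$ is psh on $Y_{reg}$ near $y$, up to a bounded function. By normality it is bounded above near $y$. Hence $c_\mu(\fa)\le\lct(Y,\fa)$, and
$$k^k=\hvol(y,\mu)\le\inf_\fa\ \lct(Y,\fa)^k\mult(\fa).$$
The right side is the normalized volume of $y\in Y$ \cite{Liu}. By \cite[Theorem 1.6]{LX}, it is smaller than $k^k$ unless $Y$ is smooth at $y$.
\end{proof}

\end{document}
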